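# Sikorski's extension theorem and Gleason's theorem are equivalent to the axiom of choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZF that if every complete Boolean algebra is injective, then the axiom of choice holds. This settles a problem raised by Luxemburg in 1964 and refutes the answer conjectured by Luxemburg and by Bell. It follows that Gleason's projectivity theorem is equivalent to the axiom of choice, even when stated for locales, de Vries algebras or the spaces of choice-free de Vries duality. The same method shows that the Hahn–Banach–Kantorovich theorem and Nachbin's extension theorem are equivalent to the axiom of choice. It also shows that whenever choice fails, there is a forcing extension in which both choice for pairs and the scalar Hahn–Banach theorem fail.

## 1. Introduction

We work in ZF. We write AC for the axiom of choice and BPI for the Boolean prime ideal theorem.

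Stone duality and de Vries duality use BPI to produce points. Bezhanishvili and Holliday [8] and Massas [20] gave choice-free versions of these dualities, and Massas derived a choice-free Tychonoff theorem from his. How much of the theory of compact Hausdorff spaces can be freed from choice in this way?

A basic test is Gleason's theorem [11]. It says that extremally disconnected compact Hausdorff spaces are projective, and that every compact Hausdorff space has a projective cover. In de Vries duality the cover of $(B,\prec)$ is simply $(B,\le)$, so its construction needs no choice. Its projectivity rests on Sikorski's extension theorem [25]:

> **SET.** Every homomorphism from a subalgebra of a Boolean algebra $A$ into a complete Boolean algebra extends to $A$.

### Previous results

The implications AC ⇒ SET ⇒ BPI are classical, and BPI does not imply AC [13]. Luxemburg [19] asked whether either implication can be reversed, and conjectured that neither can (see [5]).

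Bell [3] proved that BPI does not imply SET. He also showed that SET is equivalent to the truth of BPI in every Boolean-valued extension of the universe, and found further equivalents [3, 4, 5]. He later posed the remaining question again, expecting SET to be strictly weaker than AC [5]. To my knowledge it has remained open. For the connection between SET and compact regular frames, see Banaschewski [2].

On the forcing side, Monro [21] showed that Cohen's first model has a generic extension containing a set that cannot be linearly ordered.

In analysis, the scalar Hahn–Banach theorem follows from BPI [18], so it is strictly weaker than AC. Van Rooij asked whether Ingleton's non-archimedean Hahn–Banach theorem implies AC. Morillon [22] showed that it does not in set theory with atoms.

### New results

"Projective" and "injective" refer to epimorphisms and monomorphisms respectively. A *projective cover* of a compact Hausdorff space $X$ is a continuous surjection $E\to X$ from a projective compact Hausdorff space which is *irreducible*: no proper closed subset of $E$ maps onto $X$.

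**Theorem A.** *Each of the following is equivalent to AC.*

- **(A1)** *SET.*
- **(A2)** *If $C$ is a complete subalgebra of a complete Boolean algebra $B$, then some Boolean homomorphism $B\to C$ is the identity on $C$.*
- **(A3)** *Every extremally disconnected compact regular locale is projective among compact regular locales.*
- **(A4)** *For every complete Boolean algebra $C$, the de Vries algebra $(C,\le)$ is injective among de Vries algebras. Equivalently, its dual $dV$-space in the sense of [20] is projective among $dV$-spaces.*
- **(A5)** *Every compact Hausdorff space has a projective cover.*

*Apart from (A2), these equivalences do not need the axiom of foundation, and they hold with atoms.*

**Theorem B.** *Suppose AC fails. Then there is a nontrivial complete Boolean algebra $C$ such that both of the following have value $1$ in $V^C$.*

1. *For every integer $n\ge2$, some family of $n$-element sets has no choice function.*
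2. *The scalar Hahn–Banach theorem fails.*

Forcing preserves AC. So let $\varphi$ be any consequence of AC that implies either choice for pairs or the Hahn–Banach theorem. Then *AC holds if and only if $\varphi$ holds in every Boolean-valued extension.* This applies, for example, to BPI, the ordering principle and choice for finite sets.

A normed space has the *binary intersection property* if every family of pairwise intersecting closed balls has a common point.

**Theorem C.** *Each of the following is equivalent to AC.*

- **(C1)** (Hahn–Banach–Kantorovich) *Let $E$ be a Dedekind complete vector lattice and $p:W\to E$ a sublinear map on a real vector space. Every linear map from a subspace of $W$ to $E$ that is dominated by $p$ has a linear extension to $W$ dominated by $p$.*
- **(C2)** (Kantorovich) *Every positive operator from a majorizing subspace of a vector lattice into a Dedekind complete vector lattice has a positive extension to the whole lattice.*
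- **(C3)** (Nachbin) *Let $E$ be a real Banach space with the binary intersection property. Every bounded operator from a subspace of a Banach space into $E$ extends to the whole space with the same norm.*
- **(C4)** *Every real Banach space with the binary intersection property is the range of a bounded projection on each Banach space containing it.*
- **(C5)** (Ingleton) *Over a spherically complete, nontrivially valued, non-archimedean field, every bounded functional on a subspace of an ultrametric normed space extends to the whole space with the same norm.*
- **(C6)** *Every nonzero vector space, over any field, has a nonzero linear functional.*

That AC implies the statements in Theorems A and C is classical [1, 11, 14, 16, 23, 25]. We prove the converses.

### Method and quoted facts

A *multiple choice function* for a family $(S_i)_{i\in I}$ of nonempty sets assigns to each $i$ a nonempty finite subset of $S_i$. The axiom MC says that every such family has one. It suffices to consider disjoint families. We use two standard facts.

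- **(F1)** In ZF, MC implies AC [15, Theorem 9.1]. This uses foundation.
- **(F2)** BPI is equivalent to the statement that every proper filter on a set extends to an ultrafilter. It implies Stone duality, and it implies that every set can be linearly ordered [15, §2.3]. None of this uses foundation.

We let a group act separately on each block $S_i$ of a set of coordinates. From an object that is not invariant under the $i$-th action we then read off a finite subset of $S_i$. This pattern comes from Blass's proof that the existence of bases implies AC [9], where the objects are rational functions. Here they are regular open sets.

The finiteness property we need, Lemma 1, occurs for a two-letter alphabet in an argument of Karagila and Schlicht [17, §6]. Our use of measures on free orbits follows an idea of Foreman and Wehrung [10] and Pawlikowski [24]. We prove what we need of these ideas. Sections 2–4 use no forcing.

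## 2. The construction

Fix a family $(S_i)_{i\in I}$ of pairwise disjoint nonempty sets, with union $S$. Let $\Gamma$ be either $\mathbb Z/2$ or the free group on two generators. Fix finite sets $\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ with union $\Gamma$.

Give $\Gamma$ the discrete topology and $\Omega=\Gamma^S$ the product topology. A *condition* is a finite partial function $p$ from $S$ to $\Gamma$. The sets $[p]=\{x\in\Omega:p\subseteq x\}$ form a base of clopen sets. Each is nonempty, since $p$ can be extended by the identity element.

Let $B$ be the complete Boolean algebra of regular open subsets of $\Omega$. For $i\in I$ and $\gamma\in\Gamma$, define a homeomorphism $\tau_{i,\gamma}$ of $\Omega$ by

$$
(\tau_{i,\gamma}x)(a)=\begin{cases}\gamma\,x(a)&a\in S_i,\\ x(a)&a\notin S_i.\end{cases}
$$

It induces the automorphism $\pi_{i,\gamma}(U)=\tau_{i,\gamma}^{-1}[U]$ of $B$. Put

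$$
C=\{U\in B:\ \pi_{i,\gamma}(U)=U\text{ for all }i\in I,\ \gamma\in\Gamma\}.
$$

Automorphisms preserve complements and arbitrary joins, so $C$ is a complete subalgebra of $B$.

For $U\in B$, let $M(U)$ be the set of $\subseteq$-minimal conditions $p$ with $[p]\subseteq U$. Conditions are finite, so

$$
U=\bigcup_{p\in M(U)}[p].\tag{1}
$$

Let $M_n(U)$ consist of those $p\in M(U)$ with $|p|\le n$ and all values in $\Gamma_n$. Then $M(U)=\bigcup_n M_n(U)$.

**Lemma 1.** *Each $M_n(U)$ is finite.*

*Proof.* Suppose $M_n(U)$ is infinite. For a condition $r$, put $N(r)=\{p\in M_n(U):r\subseteq p\}$. Then $N(\varnothing)$ is infinite, and $N(r)$ is empty when $|r|>n$. Take $r$ of largest size such that $N(r)$ is infinite.

Let $q\supseteq r$ be any condition. A member of $N(r)$ whose domain meets $\operatorname{dom}q\setminus\operatorname{dom}r$ lies in one of the sets

$$
N(r\cup\{(a,\gamma)\}),\qquad a\in\operatorname{dom}q\setminus\operatorname{dom}r,\quad\gamma\in\Gamma_n.
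$$

There are finitely many such sets, and each is finite by the choice of $r$. Hence some $p\in N(r)$ satisfies $\operatorname{dom}p\cap\operatorname{dom}q=\operatorname{dom}r$. Then $p\cup q$ is a condition, and $\varnothing\ne[p\cup q]\subseteq[q]\cap U$.

Since $q\supseteq r$ was arbitrary, $[r]\subseteq\overline U$. Since $U$ is regular open, $[r]\subseteq U$. The minimality of the members of $M(U)$ now gives $N(r)\subseteq\{r\}$, a contradiction. ∎

**Lemma 2.** *Let $(U_i)_{i\in I}$ be a family in $B$. Suppose that for each $i$ there is $\gamma$ with $\pi_{i,\gamma}(U_i)\ne U_i$. Then $(S_i)_{i\in I}$ has a multiple choice function.*

*Proof.* If no member of $M(U_i)$ had domain meeting $S_i$, then by (1) every $\pi_{i,\gamma}$ would fix $U_i$. So there is a least $n_i$ such that some member of $M_{n_i}(U_i)$ has domain meeting $S_i$. Put

$$
F_i=S_i\cap\bigcup\{\operatorname{dom}p:\ p\in M_{n_i}(U_i)\}.
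$$

This set is nonempty, and it is finite by Lemma 1. ∎

## 3. Sikorski's theorem implies choice

**Proposition 3.** *Let $\Gamma=\mathbb Z/2$. If there is a Boolean homomorphism $h:B\to C$ that is the identity on $C$, then $(S_i)_{i\in I}$ has a multiple choice function.*

*Proof.* Write $\oplus$ for symmetric difference in $B$, and $\pi_i$ for the automorphism that flips all coordinates in $S_i$. For $a\in S$, let $X_a=\{x:x(a)=1\}$.

If $a,b\in S_i$, then $X_a\oplus X_b=\{x:x(a)\ne x(b)\}$ belongs to $C$. Hence $h(X_a)\oplus h(X_b)=X_a\oplus X_b$, which rearranges to

$$
X_a\oplus h(X_a)=X_b\oplus h(X_b).
$$

Let $U_i$ be the common value of $X_a\oplus h(X_a)$ for $a\in S_i$. This defines the family $(U_i)_{i\in I}$ without any choice.

For $a\in S_i$ we have $\pi_i(X_a)=\neg X_a$, while $\pi_i$ fixes $h(X_a)\in C$. Therefore $\pi_i(U_i)=\neg U_i\ne U_i$, and Lemma 2 applies. ∎

Thus (A2) implies MC, and hence AC by (F1). Now consider the following statement.

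> **(R)** Every complete Boolean algebra is a retract of every Boolean algebra that contains it as a subalgebra.

**Corollary 4.** *SET implies (R), and (R) implies AC. Neither implication uses foundation.*

*Proof.* For the first implication, extend the identity map.

Assume (R). Applied to the two-element algebra, it gives BPI. Given a disjoint family $(S_i)$ of nonempty sets, Proposition 3 gives a multiple choice function $i\mapsto F_i$, and (F2) gives a linear order on $S$. Then $i\mapsto\min F_i$ is a choice function. ∎

## 4. Gleason's theorem implies choice

To finish Theorem A, we show that each of (A3), (A4) and (A5) implies (R). The arguments are the usual ones, written out to show that they use no choice. In this section $A_0$ is a complete Boolean algebra that is a subalgebra of a Boolean algebra $A$.

**(A3) implies (R).** The ideals of $A$ form a compact regular frame $\operatorname{Idl}(A)$, whose complemented elements are the principal ideals. In $\operatorname{Idl}(A_0)$, the pseudocomplement of $J$ is the principal ideal generated by $\neg\bigvee J$. So this frame satisfies $\neg J\vee\neg\neg J=1$, which is extremal disconnectedness.

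Sending an ideal to its downward closure gives a one-to-one frame homomorphism $j:\operatorname{Idl}(A_0)\to\operatorname{Idl}(A)$. By (A3), $\operatorname{Idl}(A_0)$ is injective among compact regular frames, so $j$ has a left inverse. Frame homomorphisms restrict to Boolean homomorphisms on complemented elements. The left inverse therefore restricts to a retraction $A\to A_0$.

**(A4) implies (R).** The round-ideal functor is an equivalence from de Vries algebras to compact regular frames, and this is provable without choice ([7]; see [20, §2.2]). It sends $(A_0,\le)$ to $\operatorname{Idl}(A_0)$. So (A4) makes this frame injective, and the preceding argument applies. The two forms of (A4) are equivalent by the choice-free dual equivalence between de Vries algebras and $dV$-spaces [20, §5].

**(A5) implies BPI.** Let $Z$ be an infinite discrete space, and let $X=Z\cup\{\infty\}$ be its one-point compactification. Let $e:E\to X$ be a projective cover. The closure of $e^{-1}[Z]$ has a closed image containing $Z$, so it maps onto $X$. By irreducibility, $e^{-1}[Z]$ is dense in $E$.

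For $N\subseteq Z$, the topological sum of $N\cup\{\infty\}$ and $(Z\setminus N)\cup\{\infty\}$ is compact Hausdorff and maps onto $X$. Lifting $e$ to this sum gives a clopen set $O_N\subseteq E$ with

$$
O_N\cap e^{-1}[Z]=e^{-1}[N].
$$

By density there is only one such clopen set. It follows that $N\mapsto O_N$ is a well-defined Boolean embedding.

If $\mathcal F$ is a proper filter on $Z$, compactness gives a point $t\in\bigcap_{N\in\mathcal F}O_N$. Then $\{N:t\in O_N\}$ is an ultrafilter extending $\mathcal F$. So BPI holds by (F2).

**(A5) implies (R).** We may now use Stone duality. The Stone space $X$ of $A_0$ is extremally disconnected, so disjoint open subsets of $X$ have disjoint closures. Let $e:E\to X$ be a projective cover. We show that $e$ is one-to-one.

For open $O\subseteq E$, put $O^\#=X\setminus e[E\setminus O]$, an open subset of $X$. By irreducibility, $O^\#$ is nonempty whenever $O$ is. If $t\in O$ and $N$ is an open neighbourhood of $e(t)$, then

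$$
\varnothing\ne(O\cap e^{-1}[N])^\#\subseteq O^\#\cap N.
$$

Hence $e[O]\subseteq\overline{O^\#}$. If $O_1,O_2$ are disjoint open sets, then $O_1^\#,O_2^\#$ are disjoint, so their closures are disjoint, and so are $e[O_1],e[O_2]$. As $E$ is Hausdorff, $e$ is one-to-one, and therefore a homeomorphism.

Thus $X$ is projective, and the surjection from the Stone space of $A$ onto $X$ has a continuous section. Its dual is a retraction $A\to A_0$.

This proves Theorem A. ∎

## 5. Destroying weak choice principles by forcing

We use the following standard facts about Boolean-valued models [6]. Their proofs need no choice.

- The axioms of ZF have value $1$.
- For a complete subalgebra $C\subseteq B$ we have $V^C\subseteq V^B$. Bounded formulas with parameters in $V^C$ have the same value in both models.
- An automorphism $\pi$ of $B$ acts on names, with $\pi[\![\varphi(u)]\!]=[\![\varphi(\pi u)]\!]$. If $\pi$ fixes $C$ pointwise, it fixes every name in $V^C$.

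We never use the maximum principle. We usually omit checks on names for ground-model objects.

In this section and the next, $\Gamma$ is the free group on $\alpha,\beta$, and $B,C$ are the algebras of Section 2.

### 5.1 A generic family of free orbits

Let $\dot x\in V^B$ be the canonical name for a function $S\to\Gamma$, with $[\![\dot x(a)=\gamma]\!]=\{x:x(a)=\gamma\}$. Write $\dot x_i$ for its restriction to $S_i$. For $a\in S_i$,

$$
[\![(\pi_{i,\gamma}\dot x)(a)=\delta]\!]=\{x:\gamma x(a)=\delta\}=[\![\gamma\dot x(a)=\delta]\!].
$$

Hence

$$
[\![\pi_{i,\gamma}\dot x_i=\gamma\dot x_i]\!]=1.\tag{2}
$$

For $a,b$ in the same block and $\gamma\in\Gamma$, put

$$
K_{a,b,\gamma}=\{x:x(a)^{-1}x(b)=\gamma\}.
$$

These clopen sets belong to $C$, and for fixed $a,b$ they partition $\Omega$. They therefore define a name $\dot c\in V^C$ for a function $c:\bigcup_i(S_i\times S_i)\to\Gamma$, with

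$$
[\![\dot c(a,b)=\gamma]\!]=K_{a,b,\gamma}.
$$

In $V^B$ we have $c(a,b)=\dot x(a)^{-1}\dot x(b)$. So the identity $c(a,b)c(b,d)=c(a,d)$ holds in $V^B$, and hence in $V^C$.

In either model, define

$$
T_i=\{y:S_i\to\Gamma\ \mid\ y(a)^{-1}y(b)=c(a,b)\text{ for all }a,b\in S_i\}.
$$

For any $a\in S_i$, the members of $T_i$ are exactly the functions $b\mapsto\gamma\,c(a,b)$ with $\gamma\in\Gamma$. So $T_i$ is nonempty, and $\Gamma$ acts on it freely and transitively by left multiplication. In $V^B$, it is the orbit of $\dot x_i$.

A *selector* is a function $f$ on $I$ such that $\varnothing\ne f(i)\subsetneq T_i$ for every $i$.

**Proposition 5.** *If "there is a selector" has nonzero value in $V^C$, then $(S_i)_{i\in I}$ has a multiple choice function in $V$.*

*Proof.* There is a name $\dot f\in V^C$ such that $w=[\![\dot f\text{ is a selector}]\!]^C\ne0$. The statement

> for every $i\in I$ there are $y\in\dot f(i)$ and $\gamma\in\Gamma$ such that $y\in T_i$ and $\gamma y\notin\dot f(i)$

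is expressed by a bounded formula in $\dot f$, $\dot c$ and ground-model parameters. It has value at least $w$ in $V^C$, and so also in $V^B$.

Define $U_i=[\![\dot x_i\in\dot f(i)]\!]^B$. Every $\pi_{i,\gamma}$ fixes $\dot f$, so (2) gives

$$
\pi_{i,\gamma}(U_i)=[\![\gamma\dot x_i\in\dot f(i)]\!]^B.
$$

In $V^B$ the set $T_i$ is the orbit of $\dot x_i$. Hence, for every $i$,

$$
0\ne w\le\bigvee_{\gamma,\delta\in\Gamma}\bigl(\pi_{i,\gamma}(U_i)\wedge\neg\pi_{i,\delta}(U_i)\bigr).
$$

So some $\pi_{i,\gamma}$ moves $U_i$, and Lemma 2 applies. ∎

### 5.2 Measures give selectors

For a letter $s\in\{\alpha^{\pm1},\beta^{\pm1}\}$, let $W(s)\subseteq\Gamma$ be the set of reduced words ending in $s$. These four sets are disjoint, and

$$
\Gamma=W(\alpha)\sqcup W(\alpha^{-1})\alpha=W(\beta)\sqcup W(\beta^{-1})\beta.\tag{3}
$$

The next lemma is proved in ZF and applied inside $V^C$.

**Lemma 6.** *Let $\mathcal D$ be an algebra of subsets of $\Gamma$ that contains the sets $W(s)$ and is closed under right translations. Suppose there is a function assigning to each $y\in\bigcup_iT_i$ a finitely additive measure $\mu_y:\mathcal D\to[0,\infty)$ such that*

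$$
\mu_y(\Gamma)>0,\qquad\mu_{\gamma y}(D)=\mu_y(D\gamma)\quad(\gamma\in\Gamma,\ D\in\mathcal D).
$$

*Then there is a selector.*

*Proof.* Put $\phi(y)=\bigl(\mu_y(W(\alpha^{-1})),\ \mu_y(W(\beta^{-1}))\bigr)\in\mathbb R^2$.

Suppose $\phi$ is constant on some $T_i$, and let $y\in T_i$. Then

$$
\mu_y(W(\alpha^{-1})\alpha)=\mu_{\alpha y}(W(\alpha^{-1}))=\mu_y(W(\alpha^{-1})),
$$

and likewise for $\beta$. By (3), $2\mu_y(\Gamma)=\sum_s\mu_y(W(s))\le\mu_y(\Gamma)$, which is impossible.

So $\phi$ is nonconstant on every $T_i$. Fix an enumeration of the open rectangles with rational corners. Let $f(i)=T_i\cap\phi^{-1}[Q]$, where $Q$ is the first rectangle for which this set is neither empty nor all of $T_i$. ∎

### 5.3 Proof of Theorem B

Suppose AC fails. By (F1), some disjoint family $(S_i)$ of nonempty sets has no multiple choice function. Form $C$ from this family. By Proposition 5, "there is no selector" has value $1$ in $V^C$. We argue in $V^C$.

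For $n\ge2$, let $H_n$ be the kernel of the homomorphism $\Gamma\to\mathbb Z/n$ with $\alpha\mapsto1$ and $\beta\mapsto0$. Each $T_i$ splits into exactly $n$ orbits of $H_n$. Choosing one such orbit for every $i$ would give a selector. This proves assertion 1.

Now suppose the Hahn–Banach theorem holds. Let $\ell^\infty(T_i)$ be the space of bounded real functions on $T_i$. On the algebraic direct sum $\bigoplus_i\ell^\infty(T_i)$, the functional $p(v)=\sum_i\sup v_i$ is sublinear. Let $\lambda$ be a linear functional with $\lambda\le p$. For $v\in\ell^\infty(T_i)$ we have

$$
\inf v\le\lambda(v)\le\sup v.
$$

Thus, for $y\in T_i$, the formula $\mu_y(D)=\lambda(1_{Dy})$ defines a finitely additive probability measure on all subsets of $\Gamma$. Clearly $\mu_{\gamma y}(D)=\mu_y(D\gamma)$. Lemma 6 gives a selector, a contradiction. This proves assertion 2. ∎

## 6. Extension of operators

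### 6.1 Bounded Boolean-valued reals

We recall the vector lattice of Boolean-valued reals (Gordon [12]) in a form that needs no choice. Identify a real $r$ with the cut $\{q\in\mathbb Q:q<r\}$.

Let $A$ be a nontrivial complete Boolean algebra. A function $e:\mathbb Q\to A$ determines a name $\dot e$ for a subset of $\mathbb Q$, with $[\![q\in\dot e]\!]=e(q)$. Let $R(A)$ be the set of those $e$ such that, for some integer $n$,

$$
[\![\dot e\text{ is a real and }|\dot e|\le n]\!]=1.
$$

Suppose a formula defines, with value $1$, a unique real $r$ bounded in absolute value by a fixed integer. Then $q\mapsto[\![q<r]\!]$ is the unique element of $R(A)$ representing $r$. The operations on the reals of $V^A$ therefore make $R(A)$ a vector lattice over the ground-model reals. Write $\mathbf 1$ for the element representing the number $1$.

We have $e\le e'$ exactly when $e(q)\le e'(q)$ for all $q$. A nonempty set that is bounded above has a supremum, namely its pointwise join, which represents the union of the cuts. So $R(A)$ is Dedekind complete.

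Put $\|e\|=\inf\{t\ge0:|e|\le t\mathbf 1\}$. The infimum is attained, because the reals of $V^A$ are archimedean. Hence this is a norm, and its closed balls are the order intervals $[e-t\mathbf 1,e+t\mathbf 1]$.

If order intervals $[l_j,u_j]$ intersect pairwise, then $l_j\le u_k$ for all $j,k$, so $\sup_jl_j$ lies in all of them. Thus $R(A)$ has the binary intersection property. It is also complete: the closed balls belonging to a Cauchy filter have a common point, and the filter converges to it.

Arithmetic on cuts is absolute between $V^C$ and $V^B$. So $R(C)$ is a vector sublattice of $R(B)$, with the same unit and the induced norm.

### 6.2 Bounded projections give multiple choice

**Proposition 7.** *If there is a bounded linear projection $P$ of $R(B)$ onto $R(C)$, then $(S_i)_{i\in I}$ has a multiple choice function.*

*Proof.* For $Y\in B$, let $\chi_Y\in R(B)$ be the real that equals $1$ with value $Y$ and $0$ with value $\neg Y$. The map $Y\mapsto\chi_Y$ is finitely additive, $\|\chi_Y\|\le1$, and $P\chi_K=\chi_K$ for $K\in C$.

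The family $(P\chi_Y)_{Y\in B}$ gives a name in $V^C$ for a real-valued function $m$ on the ground-model algebra $\check B$. Let $G$ be the canonical ultrafilter on $\check C$, defined by $[\![K\in G]\!]=K$. The following hold with value $1$:

$$
m\text{ is finitely additive},\qquad|m|\le\|P\|,\qquad m(K)=1\text{ for all }K\in G.
$$

We now argue in $V^C$ and construct a selector.

For $Y\in\check B$, put

$$
m^+(Y)=\sup\{m(Y'):Y'\in\check B,\ Y'\le Y\},\qquad
\nu(Y)=\inf_{K\in G}m^+(Y\wedge K).
$$

The function $m^+$ is bounded, nonnegative and monotone. It is finitely additive, because an element below a disjoint join $Y_1\vee Y_2$ splits into its parts below $Y_1$ and $Y_2$. Since $G$ is downward directed, $\nu$ is also a finitely additive measure.

For $K\in G$ we have $m^+(K)\ge m(K)=1$, so $\nu(1_B)\ge1$. Moreover, the infimum defining $\nu$ is unchanged if taken only below a given member of $G$. Hence

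$$
\nu(Y)=\nu(Y')\quad\text{whenever }Y\wedge K=Y'\wedge K\text{ for some }K\in G.\tag{4}
$$

Let $\mathcal D$ be the algebra of ground-model subsets of $\Gamma$. It contains the sets $W(s)$ and is closed under right translations. For $a\in S$ and $D\in\mathcal D$, let $X(a,D)\in\check B$ be the ground-model clopen set $\{x:x(a)\in D\}$. For $y\in T_i$, define

$$
\mu_y(D)=\nu\bigl(X(a,D\,y(a))\bigr),\qquad a\in S_i.
$$

We check that this does not depend on $a$. Let $b\in S_i$ and $\gamma=c(a,b)$. Then $y(b)=y(a)\gamma$. Also $K=K_{a,b,\gamma}$ belongs to $G$, by the definitions of $c$ and $G$. Every $x\in K$ satisfies $x(b)=x(a)\gamma$, so

$$
X(a,D\,y(a))\wedge K=X(b,D\,y(b))\wedge K.
$$

By (4), $a$ and $b$ give the same value.

Each $\mu_y$ is a finitely additive measure with $\mu_y(\Gamma)=\nu(1_B)\ge1$. For $\delta\in\Gamma$,

$$
\mu_{\delta y}(D)=\nu\bigl(X(a,D\delta\,y(a))\bigr)=\mu_y(D\delta).
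$$

Lemma 6 gives a selector.

Thus "there is a selector" has value $1$ in $V^C$, and Proposition 5 applies. ∎

**Proof that each of (C1)–(C4) implies AC.** By (F1) and Proposition 7, it suffices to find a bounded projection $P$ of $R(B)$ onto $R(C)$, for an arbitrary family $(S_i)$.

- Under (C1), extend the identity of $R(C)$, dominated by $p(e)=\|e\|\mathbf 1$. Then $\pm Pe\le\|e\|\mathbf 1$, so $P$ is bounded.
- Under (C2), note that $R(C)$ contains $\mathbf 1$ and so majorizes $R(B)$. A positive extension $P$ of its identity again satisfies $\pm Pe\le\|e\|\mathbf 1$.
- Under (C3) or (C4), the projection exists because $R(C)$ has the binary intersection property. ∎

## 7. Linear functionals over arbitrary fields

The last two statements of Theorem C follow from the argument of Proposition 3, carried out in a field of rational functions. This is an additive variant of Blass's construction [9].

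Let $L=\mathbb Q(x_a:a\in S)$. The formula $\partial_i=\sum_{a\in S_i}\partial/\partial x_a$ defines a derivation of $L$, since each rational function involves finitely many variables. Let $k$ be the subfield on which all the $\partial_i$ vanish.

**Proposition 8.** *If there is a $k$-linear map $h:L\to k$ with $h(1)=1$, then $(S_i)_{i\in I}$ has a multiple choice function.*

*Proof.* For $a,b\in S_i$ we have $x_a-x_b\in k$, so $h(x_a)-h(x_b)=x_a-x_b$. Thus $u_i=x_a-h(x_a)$ does not depend on $a\in S_i$. Since $\partial_iu_i=1$, the finite set $\{a\in S_i:\partial u_i/\partial x_a\ne0\}$ is nonempty. ∎

Under (C6), take a nonzero $k$-linear functional $\lambda$ on $L$ and an element $w$ with $\lambda(w)\ne0$. Then $h(v)=\lambda(wv)/\lambda(w)$ is as required.

Under (C5), use the Laurent series field $k((t))$ with its $t$-adic absolute value. It is spherically complete in ZF: a chain of balls prescribes compatible initial segments of coefficients, and setting all other coefficients to zero gives a common point. The field $L((t))$ is an ultrametric normed space over $k((t))$. Extend the identity of $k((t))$ to a $k((t))$-linear map $H:L((t))\to k((t))$. For $v\in L$, let $h(v)$ be the constant coefficient of $H(v)$. Then $h$ is $k$-linear and $h(1)=1$.

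So each of (C5) and (C6) implies MC, and hence AC. This completes the proof of Theorem C. ∎

## 8. Two remarks

**Atoms separate (A1) from (C1).** In set theory with atoms, MC implies (C1). To see this, let $T\le p$ be linear on a subspace $W'$ of $W$. For $w\notin W'$, the usual one-step extension has the canonical value

$$
Tw=\inf\{p(v+w)-Tv:v\in W'\}.
$$

Given a finite set $F\subseteq W$, perform these steps along each ordering of $F$ and average the results. This gives a canonical dominated extension to the span of $W'\cup F$. A multiple choice function on the nonempty subsets of $W$ then extends $T$ to $W$ by transfinite recursion.

With atoms, MC does not imply AC [15, Chapter 9]. So in that setting the Hahn–Banach–Kantorovich theorem is strictly weaker than AC, while Sikorski's theorem is still equivalent to AC.

**A remaining question.** Theorem B does not cover countable choice or dependent choice. I do not know whether either can hold in every Boolean-valued extension of a universe in which AC fails.
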